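\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eb}{\bar e}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
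\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ca}{C}

\begin{document}
\parindent0cm

\title[Milnor number and geometric genus]{The Milnor Number and the
Geometric Genus of Complete Intersection Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complex isolated complete intersection singularity of
dimension $n\geq 2$ satisfies $\mu>2^n\cdot p_g$, where $\mu$ is the Milnor
number and $p_g$ is the geometric genus. The constant $2^n$ is optimal for
each $n$. This is the form of the corrected Durfee conjecture of Kerner and
N\'emethi which is independent of the codimension. The proof compares
$p_g$ with the multiplicities of the Jacobian module by means of the Cartier
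operator in large characteristic. For threefolds, the critical case, it
needs in addition a vanishing statement and a correlation inequality for the
filtration by the order of differential operators.
\end{abstract}

\maketitle

\section{Introduction}

By $(X,0)\subset(\C^N,0)$ we always mean an isolated complete intersection
singularity of dimension $n\geq2$ and codimension $r=N-n\geq1$, defined by
equations $f_1,\ldots,f_r$ of order at least two. In particular, $(X,0)$ is
not smooth. Since it is finitely contact determined (see \cite{Wal81}), we
may take the $f_i$ to be polynomials. We represent the germ by an irreducible
variety $X$ in a principal open subset $U\subseteq\mathbb A^N$ such that
$X\setminus\{0\}$ is smooth. We write $R$ for the coordinate ring of $U$,
$I=\langle f_1,\ldots,f_r\rangle$ and $A=R/I$. The maximal ideal of the
origin is $\m\subset A$, and $\ell$ stands for the length of a module.

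The \emph{Milnor number} $\mu$ is the $n$-th Betti number of the Milnor fibre
of $(X,0)$. If $\pi:Y\to X$ is a resolution, the \emph{geometric genus} is
\[
  p_g=\dim_\C(R^{n-1}\pi_*\cO_Y)_0=\ell(\omega_X/\pi_*\omega_Y).
\]

Durfee conjectured in \cite{Dur78} that $\mu\geq6p_g$ for surfaces, and the
corresponding inequality in dimension $n$ is $\mu\geq(n+1)!\,p_g$. For
hypersurfaces this has recently been settled. We refer to the paper of Liu,
Yau and Zhang \cite{LYZ26}, whose Section~1.2 also describes the
contributions of Du, J.~Liu and Tang. In higher codimension the inequality is
false, as Kerner and N\'emethi discovered in \cite{KN12}. They conjectured
instead that $\mu>4p_g$ for $n=2$, and that for $n\geq3$
\begin{equation}\label{eq:KN}
  \mu\geq C_{n,r}\cdot p_g,\qquad
  C_{n,r}=\frac{r(r+1)\cdots(r+n-1)}{\gamma_n},
\end{equation}
where
\[
  \gamma_n=\int_{[0,1]^r}|t|^n\,dt,\qquad |t|=t_1+\ldots+t_r.
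\]
(They express $C_{n,r}$ by Stirling numbers.) As $r$ grows, $C_{n,r}$
decreases from $(n+1)!$ to $2^n$. Their conjecture thus predicts that $2^n$
is the best constant in Durfee's problem which depends only on the dimension.
They verified the conjecture for homogeneous complete intersections in
\cite{KN13}, and they treated Newton non-degenerate ones with large Newton
diagrams in \cite{KN17}. For surfaces see also the work of Koll\'ar and
N\'emethi \cite{KoN17}.

Our main result confirms this prediction in every dimension and codimension:
\[
  \mu>2^n\cdot p_g
\]
(see Theorem~\ref{thm:main}), and $2^n$ cannot be replaced by a larger
number (see Example~\ref{ex:quadrics}). We do not prove the finer inequality
\eqref{eq:KN}. We obtain it only with $\mu+\mu'$ in place of $\mu$, where
$\mu'$ is the Milnor number of a general hyperplane section (see
Theorem~\ref{thm:first}).

In Section~\ref{sec:jacobian} we describe the multiplicities of the Jacobian
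module by a convex function of $r$ variables. In Section~\ref{sec:charp} we
bound $p_g$ by the integral of this function over the unit cube. This
suffices for $n\geq4$. For surfaces and threefolds the term $\mu'$ is too
large, and in Section~\ref{sec:low} we recover part of it on the blowing up
of the origin (see Theorem~\ref{thm:second}). Section~\ref{sec:main} combines
the two estimates.

The closest earlier arguments are those of Du and of \cite{LYZ26} for
hypersurfaces. They already use Frobenius on the first blowing up, and
\cite{LYZ26} uses logarithmic differential operators, the Cartier isomorphism
and averages of Hilbert polynomials over a cube. For one equation, operators
of order less than $p$ suffice. For $r$ equations the orders are spread around
$rp/2$, and about half of them lead to negative twists, for which no vanishing
theorem is available. Lemmas~\ref{lem:vanishing} and \ref{lem:correlation}
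deal with this difficulty.

\section{The Jacobian module}\label{sec:jacobian}

Let $X=X_n\supset X_{n-1}\supset\ldots\supset X_1$ be the sections of $X$ by
a very general flag of linear subspaces through the origin, with
$\dim X_i=i$. We put $A_i=\cO_{X_i,0}$ and denote by $\mu_i>0$ the Milnor
number of $(X_i,0)$. Let $e_0\geq2$ be the multiplicity of $X$ and
$\mu_0=e_0-1$. For $1\leq i\leq n$ we set
\begin{equation}\label{eq:ei}
  e_i=\mu_i+\mu_{i-1},\qquad \eb_i=e_i\Big/\binom{i+r-1}{i}.
\end{equation}

We identify $A^r$ with the linear forms in $A[\eta]=A[\eta_1,\ldots,\eta_r]$.
The \emph{Jacobian module} $M\subseteq\m A^r$ is generated by
\[
  \xi_j=\sum_{i=1}^r\frac{\partial f_i}{\partial x_j}\,\eta_i,
  \qquad j=1,\ldots,N.
\]
Its powers are submodules $M^k\subseteq A[\eta]_k$. We fix $c_0$ with
$\m^{c_0}A^r\subseteq M$, and we denote by $\fd$ the ideal of maximal minors
of the Jacobian matrix. By the L\^e--Greuel formula and the theory of polar
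multiplicities, $e_i$ is the Buchsbaum--Rim multiplicity of $MA_i$ (see
\cite{Gaf96}, \cite{GK99}). This means
\begin{equation}\label{eq:BR}
  \ell\big(A_i[\eta]_k/M^kA_i\big)
  =\frac{\eb_i}{i!\,(r-1)!}\,k^{i+r-1}+O(k^{i+r-2}).
\end{equation}
On the curve $X_1$ it equals the multiplicity $e(\fd A_1)$.

We use the Minkowski inequalities of Teissier, Rees and Sharp (see
\cite[Ch.~17]{HS06}). For $\m$-primary ideals $\fa,\fb$ of $A_i$ they state
\[
  e(\fa\fb)^{1/i}\leq e(\fa)^{1/i}+e(\fb)^{1/i},\qquad
  e(\fa A_{i-1})^i\leq e(\fa)^{i-1}e_0,
\]
the second one for $i\geq2$ and a hyperplane which is general with respect to
$\fa$. We also use that
$\lim_a i!\,\ell(A_i/\fb_a)/a^i=\lim_a e(\fb_a)/a^i$ for every graded family
$(\fb_a)$ of $\m$-primary ideals in the reduced excellent local ring $A_i$
(see \cite{Cut14}).

Fix $i$. For $t\in\N^r$ let $\fa_t\subseteq A_i$ be the ideal of coefficients
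of $\eta^t$ in those elements of $M^{|t|}A_i$ which involve no
lexicographically larger monomial. Then
\begin{equation}\label{eq:at}
  \fa_t\,\fa_{t'}\subseteq\fa_{t+t'},\qquad
  \m^{c_0|t|}\subseteq\fa_t\subseteq\m^{|t|}.
\end{equation}
For $t\in\Q_{\geq0}^r$ we define $V_i(t)=\lim_a e(\fa_{at})/a^i$, where $a$
runs through the positive integers with $at\in\N^r$.

\begin{lemma}\label{lem:V}
The function $V_i$ is homogeneous of degree $i$ and bounded on bounded sets.
Its restriction to $\Q_{>0}^r$ extends to a continuous convex function on
$\R_{>0}^r$. The mean value of $V_i$ on the simplex
$\Delta=\{t\in\R^r_{>0}\;|\;|t|=1\}$ is $\eb_i$.
\end{lemma}
\begin{proof}
By \eqref{eq:at} and the first Minkowski inequality $V_i^{1/i}$ is
homogeneous of degree one, subadditive and at most $c_0e_0^{1/i}|t|$. This
gives all claims but the last.

Put $\lambda(t)=\ell(A_i/\fa_t)$. An ideal containing $\m^h$ has at most
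$\ell(A_i/(\m^{h+1}+xA_i))=O(h^{i-1})$ generators, where $x$ is a parameter.
Since $\fa_{t+t'}\supseteq\m^{c_0|t'|}\fa_t$, we get
\[
  \lambda(t+t')\leq\lambda(t)+O\big(|t'|\cdot|t+t'|^{i-1}\big).
\]
Along each rational ray $i!\,\lambda$ is asymptotic to $V_i$. Enclosing
$t/|t|$ between nearby rational points from a finite set, we conclude that
$i!\,\lambda(t)=V_i(t)+o(|t|^i)$, uniformly for $t/|t|$ in a compact subset of
$\Delta$. Moreover, $\lambda(t)=O(|t|^i)$ everywhere. The left hand side of
\eqref{eq:BR} equals $\sum_{|t|=k}\lambda(t)$, and the claim follows by
comparing leading terms.
\end{proof}

\begin{corollary}\label{cor:ei}
\begin{enumerate}
\item $e_0\leq\eb_1\leq\ldots\leq\eb_n$, and
  $\eb_{i-1}^{\;i}\leq\eb_i^{\;i-1}e_0$ for $2\leq i\leq n$.
\item $e(\fd A_i)\leq r^i\,\eb_i$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) The image of $\fa_t$ in $A_{i-1}$ lies in the corresponding ideal of
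$A_{i-1}$. The flag is very general, so the second Minkowski inequality gives
$V_{i-1}\leq V_i^{1-1/i}e_0^{1/i}$. Taking mean values and applying Jensen's
inequality we obtain the second claim. The first follows from it, since
$\eb_i\geq e_0$ by \eqref{eq:at}.

(b) Let $O$ be the ring of a Rees valuation of $\fd A_i$. Then $MO$ has a
triangular basis with leading terms $a_1\eta_1,\ldots,a_r\eta_r$, and
$a_1\cdots a_r$ generates $\fd O$. The monomials of degree $k$ in this basis
form a triangular basis of $M^kO$. Hence
$\fa_tO\subseteq a_1^{t_1}\cdots a_r^{t_r}O$. Thus $\fa_{(k,\ldots,k)}$ lies
in the integral closure of $\fd^kA_i$, and
$e(\fd A_i)\leq V_i(1,\ldots,1)$. By convexity the value of $V_i$ at the
barycentre of $\Delta$ is at most $\eb_i$.
\end{proof}

\begin{lemma}\label{lem:cube}
$\displaystyle\int_{[0,1]^r}V_n(t)\,dt\leq\gamma_n\,\eb_n$.
\end{lemma}
\begin{proof}
We may assume $r\geq2$. For $0<s<r$ let $\rho$ be the uniform probability
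measure on $\{t\in\Delta\;|\;st\in[0,1]^r\}$. By homogeneity it suffices to
show $\int V_n\,d\rho\leq\eb_n$.

For $i<j$ let $\Pi_{ij}$ be the operator which averages a function over the
segments in $\Delta$ on which all coordinates except $t_i$ and $t_j$ are
constant. It preserves convexity, since it is the average over $u\in[0,1]$ of
the linear substitutions $(t_i,t_j)\mapsto(u(t_i+t_j),(1-u)(t_i+t_j))$. On
each of these segments $\rho$ is uniform on a concentric subsegment. Therefore
$\int V\,d\rho\leq\int\Pi_{ij}V\,d\rho$ for every bounded convex function
$V$. If $\Pi$ denotes the arithmetic mean of the $\Pi_{ij}$, it follows that
$\int V_n\,d\rho\leq\int\Pi^kV_n\,d\rho$ for all $k$.

The $\Pi_{ij}$ are orthogonal projections of $L^2(\Delta)$, and only the
constants are fixed by all of them. By the spectral theorem $\Pi^kV_n$
converges in $L^2(\Delta)$ to the constant $\eb_n$. Since $\rho$ has a bounded
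density, the claim follows.
\end{proof}

\section{Reduction to positive characteristic}\label{sec:charp}

This section is devoted to the following estimate, which holds in every
dimension.

\begin{theorem}\label{thm:first}
We have $n!\,p_g\leq\gamma_n\,\eb_n$. Equivalently,
$C_{n,r}\cdot p_g\leq\mu_n+\mu_{n-1}$.
\end{theorem}

The proof needs some preparation. We fix a projective resolution
$\pi:Y\to X$ which is an isomorphism over $X\setminus\{0\}$, such that
$\fd\cO_Y$ and $\m\cO_Y=\cO_Y(-E)$ are invertible and $D=E_{\mathrm{red}}$ has
simple normal crossings. By Cramer's rule $\cM=M\cO_Y\subseteq\cO_Y^r$ is
locally free of rank $r$ with determinant $\fd\cO_Y$.

\begin{remark}\label{rem:spread}
We spread these data out over a finitely generated subring of $\C$, and we pass
to geometric fibres over algebraically closed fields $K$ of arbitrarily large
characteristic $p$, keeping the notation. The subring may be enlarged finitely
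many times. By generic flatness we may thus assume that finitely many given
coherent sheaves and finitely generated graded modules are flat, and that their
higher direct images commute with base change. In particular, their lengths and
Hilbert polynomials are those of characteristic zero. The constants in
$O(\,\cdot\,)$ will not depend on the fibre.
\end{remark}

On such a fibre we set
\[
  T=A[\eta]/\langle\eta_1^p,\ldots,\eta_r^p\rangle=\bigoplus_kT^k,
  \qquad [p]=\{0,\ldots,p-1\},
\]
and we write $M^k$ also for the image of $M^k$ in $T^k$.

\begin{lemma}\label{lem:length}
Let $h\in\N$ and $\varepsilon>0$. For a suitable model and all large $p$,
\[
  \sum_k\ell\big(T^k/\m^hM^k\big)
  \leq p^N\Big(\frac{\gamma_n\,\eb_n}{n!}+\varepsilon\Big).
\]
\end{lemma}
\begin{proof}
Let $\fa'_t$ be the ideals defined like the $\fa_t\subseteq A_n$, but in
characteristic $p$. The left hand side is at most
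$\sum_{t\in[p]^r}\ell(A/\m^h\fa'_t)$.

Divide $[0,1]^r$ into cubes of side length $1/q$. Choose a multiple $a$ of $q$
such that $e(\fa_{at_0})\leq a^n(V_n(t_0)+1/q)$ for the smallest vertex $t_0$
of each cube. We include in the model generators of these finitely many ideals
and elements of the powers of $M$ which have them as leading coefficients. If
$t/p$ lies in the cube with vertex $t_0$, then \eqref{eq:at} yields
\[
  \m^h\fa'_t\supseteq\fa_{at_0}^{\lfloor p/a\rfloor}\cdot\m^{h'},
  \qquad h'=h+\lceil c_0r(p/q+a)\rceil.
\]
The colengths of all products $\fa_{at_0}^i\m^j$ are those of characteristic
zero, by generic flatness of the associated bigraded modules. The
Bhattacharya polynomial and the Minkowski inequality therefore give
\[
  \ell(A/\m^h\fa'_t)\leq\frac{p^n}{n!}
  \Big(\big(V_n(t_0)+1/q\big)^{1/n}+c_0re_0^{1/n}/q\Big)^n+O(p^{n-1}).
\]
Summing over $t$ we get a Riemann sum. For large $q$ the claim follows from
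Lemma~\ref{lem:cube}.
\end{proof}

Let $\Omega$ be the space of rational $n$-forms on $X$ and
$\Ca:\Omega\to\Omega$ the Cartier operator (see \cite[Sec.~1.3]{BK05}). It
satisfies $\Ca(h^p\omega)=h\Ca(\omega)$ and kills exact forms. In local
coordinates on a smooth variety it sends $y^a\,\frac{dy}{y}$ to
$y^{a/p}\,\frac{dy}{y}$ if $p$ divides the multiindex $a$, and to zero
otherwise. Here $\frac{dy}{y}=\frac{dy_1}{y_1}\wedge\ldots\wedge
\frac{dy_n}{y_n}$.

We denote by $W$ the set of additive maps $\phi:R\to\Omega$ with
$\phi(h^pg)=h\,\phi(g)$ for all $g,h\in R$. They extend uniquely to the local
ring $R_I$. Since $R$ is free over $R^p$, we have a bijection
\begin{equation}\label{eq:W}
  W\longrightarrow\bigoplus_{\alpha\in[p]^N}\Omega:
  \phi\mapsto\big(\phi(x^\alpha)\big)_\alpha.
\end{equation}
Elements $h\in R_I$ and the algebra
$\Lambda=K[\partial_1,\ldots,\partial_N]/
\langle\partial_1^p,\ldots,\partial_N^p\rangle$ act on $W$ by
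\[
  (h\phi)(g)=\phi(hg),\qquad
  (\partial_j\phi)(g)=\phi\Big(\frac{\partial g}{\partial x_j}\Big).
\]
The map \eqref{eq:W} is semilinear over the perfect field $K$, so it preserves
dimensions. We define
\[
  \Phi:\Lambda\otimes_K\Omega\longrightarrow W,\qquad
  \Phi(\partial^\beta\otimes\omega)(g)=\Ca(\partial^\beta g\cdot\omega).
\]

Let $W_k=\{\phi\in W\;|\;\phi(I^{k+1})=0\}$. As $\phi$ kills
$\langle f_1^p,\ldots,f_r^p\rangle$, we have $W_k=W$ for $k\geq r(p-1)$. Let
$\phi\in W_k$ and $t\in[p]^r$ with $|t|=k$. Then $g\mapsto\phi(gf^t)$ is a
$p^{-1}$-linear map $A\to\Omega$. Such maps form a one-dimensional vector space
over the function field of $X$, so there is a unique $\omega_t\in\Omega$ with
$\phi(gf^t)=t!\,\Ca(g\,\omega_t)$ for all $g$. The \emph{symbol}
\[
  \sigma_k:W_k\longrightarrow T^k\otimes_A\Omega:
  \phi\mapsto\sum_t\eta^t\otimes\omega_t
\]
is $R_I$-linear with kernel $W_{k-1}$. The Leibniz rule shows
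$\partial_jW_k\subseteq W_{k+1}$ and
\begin{equation}\label{eq:symbol}
  \sigma_{k+1}(\partial_j\phi)=\xi_j\cdot\sigma_k(\phi),\qquad
  \sigma_{|\beta|}\big(\Phi(\partial^\beta\otimes\omega)\big)
  =\xi^\beta\otimes\omega.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:first}]
Let $W'\subseteq W''\subseteq W$ consist of the maps with values in
$\pi_*\omega_Y$ and in $\omega_X$, respectively. By \eqref{eq:W} we have
$\dim_KW''/W'=p^Np_g$. The symbols of elements of $W''$ are regular on the
smooth locus, by duality for the Frobenius morphism. As $X$ is normal, they lie
in $T^k\otimes\omega_X\cong T^k$.

Choose $h$ with $\m^h\omega_X\subseteq\pi_*\omega_Y$. The Cartier operator
preserves regular forms on $Y$, so $\Phi(\Lambda\otimes\m^h\omega_X)\subseteq
W'$. By \eqref{eq:symbol} the module $\sigma_k(W'\cap W_k)$ contains
$\m^hM^k\otimes\omega_X$. Hence $p^Np_g\leq\sum_k\ell(T^k/\m^hM^k)$, and we
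conclude by Lemma~\ref{lem:length}.
\end{proof}

\section{Surfaces and threefolds}\label{sec:low}

In this section we assume $n\in\{2,3\}$ and prove a second estimate.

\begin{theorem}\label{thm:second}
\begin{enumerate}
\item If $n=2$, then
  \[
    4p_g\leq\frac{r(3r+1)}{6}\,\eb_2-\frac{2r}{3}\,\eb_1+\frac13\,e_0.
  \]
\item If $n=3$, then for every $s\in\N$
  \[
    8p_g\leq\frac{r^2(r+1)}{6}\,\eb_3+\frac{r^2}{3}\,\eb_2
    -\Big(4s+\frac23\Big)r\,\eb_1+\frac{12s^2+14s+1}{3}\,e_0.
  \]
\end{enumerate}
\end{theorem}

The proof is given at the end of the section. Let $B\subset\widetilde U$ be the
blowings up of $X\subset U$ at the origin, with $\cO_B(1)=\m\cO_B$, and let
$\nu:Y\to B$ be the induced morphism. We put $H=-E$, so that
$\nu^*\cO_B(1)=\cO_Y(H)$.

Let $\cF$ be a coherent sheaf on $\widetilde U$, supported on $B$, whose
restriction to $X\setminus\{0\}$ is an iterated extension of vector bundles on
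$X\setminus\{0\}$. The restriction map
$\mathrm{res}:H^0(B,\cF)\to H^0(X\setminus\{0\},\cF)$ has finite dimensional
kernel and cokernel. We define
\[
  L(\cF)=\dim\coker(\mathrm{res})-\dim\ker(\mathrm{res})+h^1(\cF)-h^2(\cF),
\]
and we use the same definition for sheaves on $Y$. If $\cF$ is supported over
the origin, then $L(\cF)=-\chi(\cF)$. For an exact sequence
$0\to\cF'\to\cF\to\cF''\to0$ the cohomology sequence gives
\begin{equation}\label{eq:L}
  L(\cF)\leq L(\cF')+L(\cF'').
\end{equation}
The difference is the dimension of the cokernel of
$H^0(X\setminus\{0\},\cF)\to H^0(X\setminus\{0\},\cF'')$. So equality holds if
$\cF'$ or $\cF''$ is supported over the origin.

For real $u\geq0$ we put
\[
  \cJ_u=\nu_*\omega_Y\big(D-\lceil uE\rceil\big),\qquad \cJ=\cJ_0.
\]
Then $\cJ_{u+1}=\cJ_u(1)$, and only finitely many sheaves occur for $u\leq1$.
We have $D-\lceil uE\rceil=\lceil u'H\rceil$ for $u'$ slightly smaller than $u$.
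Thus in characteristic zero relative Kawamata--Viehweg vanishing (see
\cite[Ch.~9]{Laz04}) gives for $i>0$
\begin{equation}\label{eq:KV}
  R^i\nu_*\omega_Y\big(D-\lceil uE\rceil\big)=0\quad(u\geq0),\qquad
  H^i(B,\cJ_u)=0\quad(u>0).
\end{equation}
For $0<u\leq1$ the function $Q_u(j)=L(\cJ_u(j))$, $j\in\Z$, is a polynomial,
since its first difference is a Hilbert polynomial. Part (a) of the next lemma
is the analogue of \cite[Lem.~3.1]{LYZ26}.

\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item $Q_u(j)=\sum_{i=0}^n\binom ji P_{n-i}(u)$, where $P_0=e_0$ and
  $P_n(u)\geq p_g$.
\item $P_2(u)\geq sP_1(u)-\binom{s+1}{2}e_0$ for all $s\in\N$.
\item With $v=\frac12-u$ we have
  \[
    \int_0^1P_1\,du=\frac{e_1}{2},\qquad
    \int_0^1vP_1\,du\geq-\frac{e_0}{12},\qquad
    \int_0^1v^2P_1\,du=\frac{e_1}{24}.
  \]
\end{enumerate}
\end{lemma}
\begin{proof}
The strict transform $Y_i$ of $X_i$ is smooth and transversal to $D$. For
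$j\geq0$ let $Q_{u,i}(j)$ be the colength of
$H^0\big(Y_i,\omega_{Y_i}(D-\lceil uE\rceil+jH)\big)$ in $\omega_{X_i}$, and
put $P_i(u)=Q_{u,i}(0)$. By \eqref{eq:KV} we have $Q_{u,n}(j)=Q_u(j)$, and
clearly $P_n(u)\geq p_g$. For $i\geq2$ the linear form defining $X_{i-1}$ has
divisor $Y_{i-1}+E$ on $Y_i$. The residue sequences on $X_i$ and $Y_i$ together
with \eqref{eq:KV} give $Q_{u,i}(j+1)-Q_{u,i}(j)=Q_{u,i-1}(j)$. On the curve we
have $Q_{u,1}(j)=P_1(u)+je_0$. This proves (a).

On a surface $L$ is non-negative for torsion free sheaves, as $h^2=0$. So the
polynomial $Q_{u,2}$ is non-negative at $-s$, which is (b).

Let $m_1,\ldots,m_b$ be the multiplicities of the branches of $X_1$ and let
$\delta$ be its delta invariant. Then $\sum m_i=e_0$, and
$\mu_1=2\delta-b+1$ by \cite{BG80}. Hence
\[
  P_1(u)=\delta+\sum_i\big(\lceil um_i\rceil-1\big)
  =\frac{e_1}{2}+\sum_i\Big(\lceil um_i\rceil-\frac{m_i+1}{2}\Big).
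\]
Outside a finite set the $i$-th term of the last sum is an odd function of $v$.
Its integral against $v$ is $-(m_i^2-1)/(12m_i)\geq-m_i/12$. This proves (c).
\end{proof}

The main step is the following inequality.

\begin{proposition}\label{prop:average}
We have
\[
  \int_0^1\Big(Q_u+\frac{N}{24}\,Q_u''\Big)\Big(\frac n2-u\Big)\,du
  \;\leq\;\frac{\gamma_n\,\eb_n}{n!}+
  \begin{cases}
    \frac{1}{12}\,e_1+\frac{r}{24}\,e_0&\text{if }n=2,\\[1mm]
    \frac{r^2}{24}\,\eb_2+\frac{r}{48}\,e_1&\text{if }n=3.
  \end{cases}
\]
\end{proposition}

We will obtain it by estimating $L$ of one sheaf from below and from above.

Still in characteristic zero, we choose a closed subset $\Sigma$ of the
exceptional fibre of $B$ with $\dim\Sigma\leq n-2$ and the following
properties. Over $B\setminus\Sigma$ the morphism $\nu$ is finite, and on the
chart where $x_l$ generates $\m\cO_B$ the forms $dx_1/x_l,\ldots,dx_N/x_l$
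generate $\Omega^1_Y(\log D)$. Such a set exists. Indeed, consider a general
point of a component of $D$ which is not contracted by $\nu$. There the
$d(x_j/x_l)$ generate the cotangent space of the component, by generic
smoothness, and $dx_l/x_l$ has a non-zero residue.

For a coherent sheaf $\cG$ supported on $\Sigma$ we have
$\chi(\cG(j))=\chi(\cG)+j\deg\cG$. Here $\deg\cG\geq0$ is the sum of the
degrees of the curves in $\Sigma$, each counted with the length of $\cG$ at its
generic point. For $n=2$ it is zero.

We put $\cB=\nu_*\Omega_Y^{n-1}(\log D)$ and pass to characteristic $p>2$ as in
Remark~\ref{rem:spread}. We keep the properties of $\Sigma$, the polynomials
$Q_u$ and, with the help of Serre vanishing on the model, also \eqref{eq:KV}.
We fix $c\geq1$, independent of $p$, with $H^2(B,\cB(c-1))=0$. The twists of
$\cJ$ and $\cB$ are regarded as sheaves of rational forms.

For $m\in\Z$ we define subsheaves of the constant sheaf $W$ on $B$ by
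\[
  \cF^m_k=\sum_{i\leq k}\Phi\big(\Lambda_i\otimes\cJ(m+i)\big),\qquad
  \cF^m=\cF^m_{N(p-1)},
\]
where $\Lambda_i$ is the part of degree $i$. We put
\[
  \cS_k=\cF_k^{-k}/\cF_{k-1}^{-k},\qquad
  \tau_b=\Ca\big(\cJ(b)\big),\qquad
  \cV_k=\omega_Y(D)\otimes T^k\cM.
\]
Here $\bigoplus_kT^k\cM$ is the quotient of $\Sym\cM$ by the $p$-th powers of
the sections of $\cM$. We view the vector bundle $\cV_k$ as a subsheaf of
$T^k\otimes\Omega$. Note that $\tau_{b+p}=\tau_b(1)$.

\begin{lemma}\label{lem:structure}
\begin{enumerate}
\item The $\cF^m_k$ are coherent $\cO_{\widetilde U}$-modules. The map $\Phi$
  induces an $\cO_B$-linear surjection $\Lambda_k\otimes\cJ\to\cS_k$, and
  $\cF^m_k/\cF^m_{k-1}\cong\cS_k(m+k)$.
\item The map \eqref{eq:W} identifies $\cF^m$ with
  $\bigoplus_{\alpha\in[p]^N}\tau_{m+|\alpha|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $h\in R_I$ the Leibniz rule reads
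\[
  h\cdot\Phi(\partial^\beta\otimes\omega)=\sum_{\beta'\leq\beta}
  \binom{\beta}{\beta'}\,
  \Phi\big(\partial^{\beta-\beta'}\otimes\partial^{\beta'}h\cdot\omega\big).
\]
If $h$ is a local section of $\cO_{\widetilde U}(a)$, $a\in\Z$, then
$\partial^{\beta'}h$ is a local section of $\cO_{\widetilde U}(a-|\beta'|)$.
Hence $h\cF^m_k\subseteq\cF_k^{m+a}$, and on the graded pieces $h$ acts by
multiplying $\omega$. We apply this with $a=0$, and with $h=x_l^a$ on the chart
of $x_l$. Coherence follows by induction on $k$.

(b) We have $x_j\cF^m\subseteq\cF^{m+1}$ and
$\partial_j\cF^{m+1}\subseteq\cF^m$. The operator
$\phi\mapsto\partial_j(x_j\phi)$ thus preserves $\cF^m$, and it multiplies the
component $\phi(x^\alpha)$ by $\alpha_j$. So $\cF^m$ is the direct sum of its
projections. The projection with index $\alpha$ is
$\sum_\beta\Ca\big(\partial^\beta x^\alpha\cdot\cJ(m+|\beta|)\big)$. Every term
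lies in $\tau_{m+|\alpha|}$, and the term with $\beta=\alpha$ equals it.
\end{proof}

From now on we fix
\[
  d=\frac{r(p-1)}{2},\qquad m=c-d.
\]

\begin{lemma}\label{lem:lower}
As $p\to\infty$,
\[
  p^{-N}L(\cF^m)\geq
  \int_0^1\Big(Q_u+\frac{N}{24}\,Q_u''\Big)\Big(\frac n2-u\Big)\,du-o(1).
\]
\end{lemma}
\begin{proof}
Let $1\leq b\leq p$ and $u=b/p$. By its local description, $\Ca$ maps
$\omega_Y(D-bE)$ onto $\omega_Y(D-\lceil uE\rceil)$. Thus
$\tau_b\subseteq\cJ_u$, and $\cJ_u/\tau_b$ is supported on $\Sigma$. The
functor $H^2$ is right exact on coherent sheaves on $B$, so \eqref{eq:KV} gives
$H^2(\tau_b)=0$ and then $H^1(\cJ_u/\tau_b)=0$. Therefore
\begin{equation}\label{eq:tau}
  L(\tau_{b+pj})=Q_u(j)+\chi\big((\cJ_u/\tau_b)(j)\big)
  \geq Q_u(j)+j\deg(\cJ_u/\tau_b)
\end{equation}
for all $j\in\Z$.

The polynomial $\sum_{\alpha\in[p]^N}z^{|\alpha|}$ vanishes to order $N>n$ at
every complex $p$-th root of unity other than $1$. Hence each residue class of
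$|\alpha|$ modulo $p$ contains $p^{N-1}$ indices $\alpha$, and on it the moments
of $|\alpha|$ up to order $n$ are the same as on all of $[p]^N$. For fixed $b$
write $m+|\alpha|=b+pj$. Then $j$ has mean $\frac n2-u+O(1/p)$ and variance
$\frac{N}{12}+O(1/p)$. For $n=3$ its third central moment is zero and its mean
is positive, so the last term of \eqref{eq:tau} has a non-negative mean. For
$n=2$ this term is zero. The mean of $L(\tau_{m+|\alpha|})$ over the residue
class is thus at least
$\big(Q_u+\frac N{24}Q_u''\big)\big(\frac n2-u\big)-O(1/p)$. We sum over $b$ and
apply Lemma~\ref{lem:structure}~(b).
\end{proof}

\begin{lemma}\label{lem:vanishing}
The symbol $\sigma_k:\cS_k\to\nu_*\cV_k$ is an isomorphism on
$B\setminus\Sigma$, and $H^i(B,\cS_k(c))=0$ for all $i>0$ and all $k$.
\end{lemma}
\begin{proof}
Let $\cZ_k$ be the kernel of $\Lambda_k\otimes\cJ\to\cS_k$. For a rational
$(n-1)$-form $\zeta$ and $P\in\Lambda_{k-1}$ the identity
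$\Ca(d(g\zeta))=0$ gives
\[
  \Phi\Big(\sum_j\partial_jP\otimes dx_j\wedge\zeta\Big)=-\Phi(P\otimes d\zeta).
\]
If $\zeta$ is a section of $\cB(-1)$, then $dx_j\wedge\zeta$ is a section of
$\cJ$ and $d\zeta$ is a section of $\cJ(-1)$. The right hand side then lies in
$\cF^{-k}_{k-1}$. So $\cZ_k$ contains the image of the $\cO_B$-linear map
\[
  \theta:\Lambda_{k-1}\otimes\cB(-1)\longrightarrow\Lambda_k\otimes\cJ:
  P\otimes\zeta\mapsto\sum_j\partial_jP\otimes dx_j\wedge\zeta.
\]
Consider the complex of vector bundles on $Y$
\[
  0\longrightarrow T_Y(-\log D)(-H)\xrightarrow{(dx_j)}\cO_Y^N
  \xrightarrow{(\xi_j)}\cM\longrightarrow0.
\]
Over $B\setminus\Sigma$ the first map is the inclusion of a subbundle, and
comparing ranks we see that the complex is exact there. Moreover,
$\Omega^{n-1}_Y(\log D)=\omega_Y(D)\otimes T_Y(-\log D)$, and $\nu_*$ is exact
over $B\setminus\Sigma$. Hence on $B\setminus\Sigma$ the composition
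\[
  \coker(\theta)\longrightarrow\cS_k\longrightarrow\nu_*\cV_k,
\]
which is described by \eqref{eq:symbol}, is an isomorphism. The first arrow is
surjective, so both arrows are isomorphisms there.

In particular, $\cZ_k/\mathrm{im}(\theta)$ is supported on $\Sigma$ and has no
$H^2$. Since $H^2(\cB(c-1))=0$, it follows that $H^2(\cZ_k(c))=0$. Together
with \eqref{eq:KV} for $\cJ(c)$ this gives the vanishing.
\end{proof}

We denote by $\cK_k$ and $\cC_k$ the kernel and the cokernel of
$\sigma_k:\cS_k\to\nu_*\cV_k$. Both are supported on $\Sigma$. The kernels need
not be small, but the next lemma shows that on average they occur in order at
least $d$.

\begin{lemma}\label{lem:correlation}
Let $n=3$.
\begin{enumerate}
\item $\deg R^i\nu_*\cV_k=0$ for $i>0$, and $\deg\cC_k=O(p^r)$.
\item $\sum_k(k-d)\deg\cK_k\geq-O(p^{N-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Over the generic point of a curve $\Gamma\subseteq\Sigma$ the fibre of $\nu$
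has dimension at most one, and $R^1\nu_*\omega_Y(D)=0$. So at this point the
tensor product of $\omega_Y(D)$ with any globally generated sheaf has no higher
direct images. This applies to $T^k\cM$ and proves the first claim. It also
applies to the kernel of $\Sym^k\cM\to T^k\cM$, which is generated by the
sections $\xi_j^p\xi^\beta$. Hence, at the generic point of $\Gamma$, the sheaf
$\cC_k$ is a quotient of
\[
  \cC'_k=\coker\Big(K[\xi]_k\otimes\cJ\longrightarrow
  \nu_*\big(\omega_Y(D)\otimes\Sym^k\cM\big)\Big),
\]
where $K[\xi]$ is the polynomial ring in $N$ variables. Now
$\Spec_Y\Sym\cM$ is irreducible of dimension $N$ and proper over
$B\times\mathbb A^N$. Thus $\bigoplus_k\cC'_k$ is a coherent sheaf on its image.
It vanishes over $B\setminus\Sigma$, so its support has dimension at most $N-1$.
The fibre of the support over the generic point of $\Gamma$ has dimension at
most $N-2=r+1$. Therefore $\deg\cC'_k=O((k+1)^r)$. This graded module is defined
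in characteristic zero, so the bound is uniform in $p$ by
Remark~\ref{rem:spread}. Finally, $\cC_k=0$ for $k>2d$.

(b) We put
\[
  \cN_k=\sigma_k\big(\cF^{-k}\cap W_k\big),\qquad
  \cG_k=(\cF^m\cap W_k)/\cF^m_k.
\]
By Lemma~\ref{lem:vanishing} the $\cG_k$ are supported on $\Sigma$. They vanish
for $k<0$ and for large $k$. The snake lemma gives exact sequences
\[
  0\to\cK_k(m+k)\to\cG_{k-1}\to\cG_k\to
  \big(\cN_k/\sigma_k(\cS_k)\big)(m+k)\to0.
\]
Summation by parts yields
\[
  \sum_k(k-d)\Big(\deg\cK_k-\deg\big(\cN_k/\sigma_k(\cS_k)\big)\Big)
  =\sum_k\deg\cG_k\geq0.
\]
Let $\cN_k'=\cN_k/(\cN_k\cap\nu_*\cV_k)$. By (a) its degree differs from that of
$\cN_k/\sigma_k(\cS_k)$ by $O(p^r)$. Since $r+2=N-1$, it remains to show
\begin{equation}\label{eq:chebyshev}
  \sum_k(k-d)\,\ell(\cN'_k)\geq0
\end{equation}
for the lengths at the generic point of each curve $\Gamma\subseteq\Sigma$.

We pass to the stalks at this point. Let $\Omega'\subset\Omega$ consist of the
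forms with at most a simple pole along each component of $D$ whose image
contains $\Gamma$. General $K$-linear combinations $z_1,\ldots,z_r$ of the
$\xi_j$ form a basis of $\cM$ at the generic points of $D$. An element of
$\cN_k$ can be written uniquely as $\sum z^t\otimes\omega_t$ with $t\in[p]^r$
and $|t|=k$. It is regular outside $D$. Hence it lies in $\nu_*\cV_k$ if and
only if all $\omega_t$ lie in $\Omega'$.

Thus $\cN'_k$ is a submodule of $\bigoplus_tz^t\otimes\Omega/\Omega'$. Let
$U_t\subseteq\Omega/\Omega'$ be the module of coefficients of $z^t$ in those of
its elements which involve no lexicographically larger monomial. Then
$\ell(\cN'_k)=\sum_{|t|=k}\ell(U_t)$. By \eqref{eq:symbol} we have
$z_i\cN_k\subseteq\cN_{k+1}$. So $\ell(U_t)$ is a non-decreasing function of
each $t_i$ on $[p]^r$, and Chebyshev's sum inequality gives
\[
  \sum_{t\in[p]^r}\Big(t_i-\frac{p-1}{2}\Big)\,\ell(U_t)\geq0.
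\]
The sum of these inequalities for $i=1,\ldots,r$ is \eqref{eq:chebyshev}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:average}]
By \eqref{eq:L} and Lemma~\ref{lem:structure}~(a),
\begin{equation}\label{eq:upper}
  L(\cF^m)\leq\sum_kL\big(\cS_k(c)\big)+
  \sum_k\Big(L\big(\cS_k(c+k-d)\big)-L\big(\cS_k(c)\big)\Big).
\end{equation}
Choose $h$, independent of $p$, with $\m^h\omega_X\subseteq H^0(\cJ(c))$. The
image of $H^0(\cS_k(c))$ in $T^k\otimes\omega_X$ contains
$\m^hM^k\otimes\omega_X$. By Lemma~\ref{lem:vanishing} we thus have
$L(\cS_k(c))\leq\ell(T^k/\m^hM^k)$. By Lemma~\ref{lem:length} the first sum in
\eqref{eq:upper} is at most $p^N(\gamma_n\eb_n/n!+\varepsilon)$.

For the second sum we use that, by the Leray spectral sequence,
\[
  L\big(\cS_k(j)\big)=L\big(\cV_k(jH)\big)+\chi\big(\cC_k(j)\big)
  -\chi\big(\cK_k(j)\big)+\sum_{i>0}(-1)^i\chi\big(R^i\nu_*\cV_k(j)\big).
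\]
For $n=2$ only the first term on the right depends on $j$. For $n=3$ we apply
Lemma~\ref{lem:correlation}. In both cases the second sum in \eqref{eq:upper} is
at most
\[
  \sum_k\Big(L\big(\cV_k((c+k-d)H)\big)-L\big(\cV_k(cH)\big)\Big)+O(p^{N-1}).
\]
We have $L(\cV_k((j+1)H))-L(\cV_k(jH))=\chi(E,\cV_k(jH))$. If $y_1,\ldots,y_r$
are the Chern roots of $\cM$, those of $T^k\cM$ are the $t\cdot y$ with
$t\in[p]^r$ and $|t|=k$. By Riemann--Roch the last sum is therefore
$p^N\Theta+O(p^{N-1})$, where
\[
  \Theta=\int_{[0,1]^r}\int_0^{w}
  \frac{(t\cdot y+bH)^{n-1}\cdot E}{(n-1)!}\;db\,dt,
  \qquad w=|t|-\frac r2.
\]
Write $c_1=c_1(\cM)=\sum y_i$. The variables $t_i-\frac12$ are independent and
symmetric with variance $\frac1{12}$. Expanding in them we obtain
\[
  \Theta=\frac{c_1\cdot E}{12}+\frac{r\,H\cdot E}{24}\quad(n=2),\qquad
  \Theta=\frac{c_1^2\cdot E}{24}+\frac{r\,c_1\cdot H\cdot E}{48}\quad(n=3).
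\]
Since $\det\cM=\fd\cO_Y$, these intersection numbers are mixed multiplicities:
$H^{n-1}\cdot E=e_0$ and $c_1^i\cdot H^{n-1-i}\cdot E=e(\fd A_i)$ for $0<i<n$.
We have $e(\fd A_1)=e_1$, and $e(\fd A_2)\leq r^2\eb_2$ by
Corollary~\ref{cor:ei}. Comparing with Lemma~\ref{lem:lower} and letting first
$p\to\infty$ and then $\varepsilon\to0$ we get the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second}]
We bound the left hand side in Proposition~\ref{prop:average} from below by
Lemma~\ref{lem:Q}, writing again $v=\frac12-u$.

For $n=2$ it equals
\[
  \int_0^1\Big(P_2+\big(\tfrac12+v\big)P_1+
  \big(\tfrac{v^2}{2}-\tfrac18+\tfrac{r+2}{24}\big)e_0\Big)du
  \;\geq\;p_g+\frac{e_1}{4}+\frac{r-2}{24}\,e_0.
\]
Since $\gamma_2=r(3r+1)/12$ and $e_1=r\eb_1$, this gives (a).

For $n=3$ the coefficient of $e_0$ in the integrand is an odd function of $v$.
So the left hand side equals
\begin{multline*}
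  \int_0^1\Big(P_3+(1+v)P_2+
  \big(\tfrac{v+v^2}{2}+\tfrac{r+3}{24}\big)P_1\Big)du\\
  \geq p_g+s\Big(\frac{e_1}{2}-\frac{e_0}{12}\Big)-\binom{s+1}{2}e_0
  -\frac{e_0}{24}+\frac{r+4}{48}\,e_1.
\end{multline*}
Since $\gamma_3=r^2(r+1)/8$, this gives (b).
\end{proof}

\section{The corrected Durfee inequality}\label{sec:main}

We can now put the two estimates together.

\begin{theorem}\label{thm:main}
Let $(X,0)$ be a complex isolated complete intersection singularity of
dimension $n\geq2$ which is not smooth. Then $\mu>2^n\cdot p_g$.
\end{theorem}
\begin{proof}
We use \eqref{eq:ei} and Corollary~\ref{cor:ei}~(a) without further mention.
Together with the inequality of arithmetic and geometric means the latter gives
\begin{equation}\label{eq:amgm}
  n\,\eb_{n-1}\leq(n-1)\,\eb_n+e_0.
\end{equation}

\smallskip
\emph{Case $n=2$.} Here $\mu=e_2-e_1+e_0-1$, and Theorem~\ref{thm:second}~(a)
yields
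\[
  \mu-4p_g\geq\frac r3(\eb_2-\eb_1)+\frac23\,e_0-1>0.
\]

\smallskip
\emph{Case $n\geq3$, $r=1$.} For hypersurfaces $\mu_{n-1}\leq\mu_n$ by
\cite{Tei73}. Theorem~\ref{thm:first} gives $(n+1)!\,p_g\leq2\mu$, and
$(n+1)!>2^{n+1}$. From now on let $r\geq2$.

\smallskip
\emph{Case $n=3$.} We have
\[
  \mu=\frac{r(r+1)(r+2)}{6}\,\eb_3-\frac{r(r+1)}{2}\,\eb_2+r\,\eb_1-e_0+1.
\]
Theorem~\ref{thm:first} and \eqref{eq:amgm} give
\[
  \mu-8p_g\geq\frac{r(r+1)}{6}(2\eb_3-3\eb_2)+r\,\eb_1-e_0+1
  \geq1-\frac{(r-2)(r-3)}{6}\,e_0.
\]
This settles $r=2$ and $r=3$. For $r\geq4$ we use Theorem~\ref{thm:second}~(b).
With $\eb_3=x^3e_0$ we have $\eb_2\leq x^2e_0$, and thus
\[
  \frac{\mu-8p_g}{e_0}>\frac{r(r+1)}{3}\,x^3-\frac{r(5r+3)}{6}\,x^2
  +4s\Big(r-s-\frac76\Big)+\frac{5r-4}{3}.
\]
For $s=\lfloor\frac{r-1}{2}\rfloor$ the last two terms add up to at least
$r^2-\frac23(r+1)$. The minimum of the first two terms for $x\geq0$ is
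\[
  -\frac{r(5r+3)^3}{162\,(r+1)^2}\geq-\frac{125}{162}\,r^2,
\]
where the inequality amounts to $25r^2-10r-27\geq0$. Finally,
$\frac{37}{162}r^2>\frac23(r+1)$ for $r\geq4$.

\smallskip
For the remaining cases we put $g_n=2^n\gamma_n$. This is the $n$-th moment of
a sum $S$ of $r$ independent variables $u_i$ which are uniform on $[0,2]$. One
computes
\[
  g_4=r^4+2r^3+\tfrac13r^2-\tfrac2{15}r,\qquad
  g_5=r^5+\tfrac{10}3r^4+\tfrac53r^3-\tfrac23r^2.
\]
Theorem~\ref{thm:first} reads $n!\,2^np_g\leq g_n\,\eb_n$.

\smallskip
\emph{Case $n=4$.} We have $\mu=e_4-e_3+\mu_2$ and
$\mu_2>e_2-e_1\geq\binom r2e_0$. By \eqref{eq:amgm},
\begin{align*}
  24(\mu-16p_g)&>\big(r^3+\tfrac53r^2+\tfrac2{15}r\big)\eb_4
  -r(r+1)(r+2)\,e_0+12r(r-1)\,e_0\\
  &\geq\big(12r(r-1)-\tfrac43r^2-\tfrac{28}{15}r\big)\,e_0>0.
\end{align*}

\smallskip
\emph{Case $n\geq5$.} We have
\[
  n!\,\mu>n!\,(e_n-e_{n-1})\geq(r-1)\,r\cdots(r+n-2)\,\eb_n.
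\]
It thus suffices to show $g_n\leq(r-1)\,r\cdots(r+n-2)$. For $n=5$ the
difference of the two sides is $\frac r3(5r^3+10r^2-13r-18)$, which is positive
for $r\geq2$. Integration by parts gives
\[
  g_{n+1}-r\,g_n
  =n\cdot\mathbb E\Big[\sum_i\frac{u_i(2-u_i)}{2}\,S^{n-1}\Big]
  \in\Big[0,\frac{nr}{2}\,g_{n-1}\Big]
\]
for all $n\geq1$. Hence $r\,g_{n-1}\leq g_n$ and
$g_{n+1}\leq(r+\frac n2)\,g_n\leq(r+n-1)\,g_n$ for $n\geq2$. The claim follows
by induction on $n$.
\end{proof}

That no better constant is possible was observed by Kerner and N\'emethi
\cite{KN12}, \cite{KN13}. Intersections of quadrics already show it.

\begin{example}\label{ex:quadrics}
Let $X$ be the cone over a smooth complete intersection of $r$ quadrics in
$\mathbb P^{n+r-1}$. Then $\eb_n=e_0=2^r$, and $p_g$ is the dimension of the part
of degree at most $r-n$ of the homogeneous coordinate ring. Thus
\[
  \mu<e_n=2^r\binom{n+r-1}{n},\qquad p_g=2^{r-n}\binom rn.
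\]
Together with Theorem~\ref{thm:main} this shows that $\mu/p_g$ tends to $2^n$
as $r\to\infty$.
\end{example}

\begin{corollary}
For each $n\geq2$ the infimum of $\mu/p_g$ over all non-rational isolated
complete intersection singularities of dimension $n$ is $2^n$, and it is not
attained.
\end{corollary}

\end{document}
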